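\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\setlist[enumerate]{label=\textup{(\roman*)},topsep=5pt,itemsep=3pt}

\title{Exponentially many solutions to the unit equation\\ in positive characteristic}
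\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a multiplicative group of rank $r$ in a field. The known upper bounds for the number of solutions of $x+y=1$ in $\Gamma$ are exponential in $r$. We prove that exponential growth does occur in every positive characteristic $p$. Whenever $r\geq Cp^{5/6}$, there is a group of rank at most $r$ with at least
\[
 \exp\bigl(c\,r\,p^{-5/6}\bigr)
\]
solutions that are not $p$-th powers, where $c$ and $C$ are absolute positive constants. Thus the upper bound of Koymans and Pagano is optimal apart from the base of the exponential. In characteristic zero, we construct groups of real algebraic numbers of rank at most $r$ with at least
\[
 \exp\left(\frac{c\,r}{(\log r)^4(\log\log r)^8}\right)
\]
solutions. Hence the exponent in the Beukers--Schlickewei bound is optimal up to logarithmic factors.
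\end{abstract}

\section{Introduction}\label{sec:introduction}

The unit equation asks for two elements of a finitely generated multiplicative group whose sum is one. Evertse \cite{Evertse} and Beukers and Schlickewei \cite{BS} bounded the number of solutions by an exponential function of the rank. The classical examples, due to Erd\H{o}s, Stewart, and Tijdeman \cite{EST} and to Konyagin and Soundararajan \cite{KS}, have only about $\exp(r^{\theta})$ solutions, with $\theta<1$. The problem is to decide whether the exponential dependence on the rank is necessary. We settle this problem in every positive characteristic, and we come within logarithmic factors in the exponent in characteristic zero.

\subsection{The unit equation and previous results}

Let $K$ be a number field or the function field of a curve over a finite field. Let $S$ be a finite nonempty set of places of $K$ that contains all archimedean places. An \emph{$S$-unit} is an element of $K^\times$ whose valuation is zero at every place outside $S$. The $S$-units form a finitely generated group of rank $|S|-1$. We study the equation
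\begin{equation}\label{eq:unit}
 x+y=1
\end{equation}
in this group. Constants implied by $\ll$, $\gg$ and $\asymp$ are absolute, and $\log$ is the natural logarithm.

For a number field of degree $d$, Evertse \cite{Evertse} showed that \eqref{eq:unit} has at most $3\cdot7^{d+2|S|}$ solutions in $S$-units. Beukers and Schlickewei \cite{BS} removed the reference to the field: a subgroup of $(\mathbb C^\times)^2$ of rank $r$ contains at most $2^{8r+8}$ solutions $(x,y)$. See \cite{EG} for the history and applications of these estimates.

In characteristic $p$, a solution $(x,y)$ of \eqref{eq:unit} gives another solution $(x^p,y^p)$, so some normalization is needed. Let $M_p(r)$ be the largest possible number of solutions of
\begin{equation}\label{eq:general}
 ax+by=1,\qquad (x,y)\in G,
\end{equation}
where $K$ is any field of characteristic $p$, the group $G\subseteq(K^\times)^2$ has rank at most $r$, and $a,b\in K^\times$ satisfy $(a,b)^n\notin G$ for all $n\geq1$. Voloch \cite{Voloch} proved that $M_p(r)$ is finite, and conjectured a bound independent of $p$. Koymans and Pagano \cite{KP} confirmed this by proving
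\begin{equation}\label{eq:KP}
 M_p(r)\leq31\cdot19^{r+1}.
\end{equation}

In the other direction, Erd\H{o}s, Stewart, and Tijdeman \cite{EST} found sets of $s$ rational primes for which \eqref{eq:unit} has at least $\exp\bigl((4-o(1))\sqrt{s/\log s}\bigr)$ solutions. They conjectured that the maximum over $\Q$ is $\exp(s^{2/3+o(1)})$. Konyagin and Soundararajan \cite{KS} raised the lower bound to
\begin{equation}\label{eq:KS}
 \exp\bigl(s^{2-\sqrt2-o(1)}\bigr).
\end{equation}
More recently, Bloom, Sawin, Schildkraut, and Zhelezov \cite{BSSZ} used number fields of large degree to obtain new lower bounds for unit equations in sufficiently many unknowns. Here we also let the field vary, but we keep two unknowns.

\subsection{Main theorems}

Our first result concerns global function fields.

\begin{theorem}\label{thm:positive}
There are absolute constants $c,C>0$ with the following property. For every prime $p$ and every integer $s\geq Cp^{5/6}$, there are a global function field $K$ of characteristic $p$ and a set $S$ of at most $s$ places of $K$ such that \eqref{eq:unit} has at least
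\[
 \exp\bigl(c\,s\,p^{-5/6}\bigr)
\]
solutions in $S$-units for which $x$ is nonconstant and has only simple zeros.
\end{theorem}

A function with a simple zero is not a $p$-th power. Consequently, none of these solutions is a Frobenius power of another. The theorem determines the order of growth of $\log M_p(r)$.

\begin{corollary}\label{cor:order}
For every prime $p$ there is $c_p>0$ such that, for all sufficiently large $r$,
\[
 \mathrm e^{c_pr}\leq M_p(r)\leq31\cdot19^{r+1}.
\]
\end{corollary}

The second theorem concerns number fields.

\begin{theorem}\label{thm:zero}
There is an absolute constant $c>0$ with the following property. For every sufficiently large integer $s$, there are a totally real number field $L$ and a set $S$ of at most $s$ places of $L$, including the archimedean ones, such that \eqref{eq:unit} has at least
\[
 \exp\left(\frac{c\,s}{(\log s)^4(\log\log s)^8}\right)
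\]
solutions in $S$-units.
\end{theorem}

In particular, the Beukers--Schlickewei bound cannot be replaced by $\exp(O(r^{1-\varepsilon}))$ for any $\varepsilon>0$, even for groups of real numbers.

\begin{remark}
We do not decide whether fully exponential growth occurs in characteristic zero. The fields in both theorems depend on $s$, so neither theorem bears on the conjecture of Erd\H{o}s, Stewart, and Tijdeman for the fixed field $\Q$.
\end{remark}

\subsection{The main counting tools}

Theorem~\ref{thm:positive} follows from an estimate that applies to every curve with enough rational points. Throughout, curves are smooth, projective and geometrically irreducible.

\begin{theorem}\label{thm:curve}
Let $Y$ be a curve of genus $g$ over $\Fq$, where $q\geq4$. Let $k,h,m$ be positive integers such that
\[
 m\leq h,\qquad |Y(\Fq)|\geq2kh,\qquad k^h\geq q^{m+2g}.
\]
Then there is a set $S$ of at most $(2k+1)h$ places for which at least
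\[
 \frac{k^{2h+m}}{q^{h+4g}\,\mathrm e^{kh/q}}
\]
nonconstant functions $x\in\Fq(Y)$ have only simple zeros and have the property that $x$ and $1-x$ are $S$-units.
\end{theorem}

For Theorem~\ref{thm:zero}, let $p_1<p_2<\cdots$ be the rational primes. Given an integer $t\geq2$, put
\begin{equation}\label{eq:field}
 K_t=\Q(\sqrt{p_1},\ldots,\sqrt{p_t}),\qquad d=2^t,\qquad R=4p_1\cdots p_t.
\end{equation}
As usual, $\pi(X)$ is the number of primes up to $X$.

\begin{theorem}\label{thm:quadratic}
With the notation \eqref{eq:field}, put $m=\lceil d\log R\rceil$. Suppose that a real number $X$ and an integer $k$ satisfy
\[
 2p_t\leq X\leq R,\qquad k\geq\mathrm e^7X^{4/5},\qquad
 \frac d2\bigl(\pi(X)-\pi(X/2)\bigr)\geq5km.
\]
Then there are a totally real extension $L/K_t$ of degree at most two and a set $S$ of at most $24km$ places of $L$ such that \eqref{eq:unit} has at least $\mathrm e^{3m}$ solutions in $S$-units.
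\end{theorem}

\subsection{Background and main ideas}

The proof of Theorem~\ref{thm:curve} adapts the two-step pigeonhole argument of Konyagin and Soundararajan \cite{KS} to a curve of arbitrary genus. We first find many functions that have their zeros and poles at rational points and take the value one at $m$ further rational points. Such functions also underlie the multiplicative lattices of Rosenbloom and Tsfasman \cite{RT}. We then choose the most popular divisor for the remaining zeros of $1-x$ and add its support to $S$.

The following balance explains the result; the precise choices appear in Section~\ref{sec:positive}. Write $k=q^\kappa$ and suppose that $h$ is a large multiple of $g$. We may take $m$ close to $\kappa h$, and Theorem~\ref{thm:curve} then gives about $q^{(\kappa^2+2\kappa-1)h}$ solutions. This is exponentially large once $\kappa>\sqrt2-1$. On the projective line, the condition $2kh\leq q+1$ restricts $h$ to about $q^{2-\sqrt2}$, which accounts for the exponent in \eqref{eq:KS}. By contrast, the curves of Ihara \cite{Ihara}, Tsfasman, Vl\u{a}du\c{t}, and Zink \cite{TVZ}, and Garcia and Stichtenoth \cite{GS} have about $\sqrt q\,g$ rational points, with $q$ fixed and $g$ unbounded. They permit every $\kappa<1/2$. Since $\sqrt2-1<1/2$, we can keep $k$ fixed and let $h$ tend to infinity.

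We know of no family of number fields that plays this role with $k$ fixed. Infinite towers in which prescribed primes have bounded residue degree are constructed in \cite{HMR}, but we need more such primes, relative to the root discriminant, than that method provides. We use multiquadratic fields instead. All their residue degrees are at most two, while the logarithm of the root discriminant grows only slightly faster than the logarithm of the degree.

In these fields we replace the collision argument by a more efficient construction. Start with an element $F$ and an ideal $\fm$, both composed of small primes apart from a fixed factor of $F$. Choose a small solution of $a^2\equiv F\pmod{\fm^2}$, and set
\[
 x=\frac{a+\sqrt{a^2-F}}{a-\sqrt{a^2-F}}.
\]
Both the numerator and the denominator divide $F$. Because $a^2-F$ has the large square factor $\fm^2$, many choices lead to the same quadratic extension. Forcing a square factor in this manner is familiar from work of Murty \cite{Murty} and Soundararajan \cite{Sound} on the divisibility of class numbers. Here it lowers the threshold for $\kappa$ from $\sqrt2-1$ to $2/5$, which leads to the fourth power of the logarithm in Theorem~\ref{thm:zero}.

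Section~\ref{sec:preliminaries} contains the facts about curves and multiquadratic fields that we need. Theorem~\ref{thm:curve} is proved in Section~\ref{sec:collisions}. Section~\ref{sec:positive} deduces Theorem~\ref{thm:positive}, Corollary~\ref{cor:order} and a consequence for elliptic curves. Theorems~\ref{thm:quadratic} and~\ref{thm:zero} are proved in Sections~\ref{sec:quadratic} and~\ref{sec:zero}, respectively.

\section{Preliminaries}\label{sec:preliminaries}

The first two subsections are used in positive characteristic, and the third is used in characteristic zero. We repeatedly apply the inequality $\binom nj\geq(n/j)^j$, valid for $1\leq j\leq n$.

\subsection{Divisors on curves}

Let $Y$ be a curve of genus $g$ over $\Fq$. We identify a set of rational points with the sum of its elements as a divisor. For a nonempty set $M\subseteq Y(\Fq)$, let $\Pic^0_M(Y)$ be the group of degree-zero divisors with support disjoint from $M$, modulo the divisors of functions that equal one at every point of $M$.

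\begin{lemma}\label{lem:divisors}
Suppose that $q\geq4$.
\begin{enumerate}
\item If $|M|=m\geq1$, then $|\Pic^0_M(Y)|\leq q^{2g+m-1}$.
\item For each $i\geq0$, there are at most $2q^{2g+i}$ effective divisors of degree $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the number of divisor classes of degree zero. The Hasse--Weil theorem \cite[Chapter~5]{Stichtenoth} gives $J\leq(1+\sqrt q)^{2g}\leq q^{2g}$. The kernel of the natural map from $\Pic^0_M(Y)$ to the group of these classes is $(\Fq^\times)^m/\Fq^\times$, which proves (i).

There are at most $J$ classes of degree $i$. The Riemann--Roch space of such a class has dimension at most $i+1$. The class therefore contains at most $(q^{i+1}-1)/(q-1)\leq2q^i$ effective divisors, which proves (ii).
\end{proof}

\subsection{Curves with many points}

We use two classical families. The first exists over every finite field of square order. The second has more closely spaced genera, and serves only to improve the dependence on $p$.

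\begin{lemma}\label{lem:towers}
The following statements hold.
\begin{enumerate}
\item \textup{\cite{GS}} For every prime power $\ell$ and every integer $j\geq1$, there is a curve over $\mathbb F_{\ell^2}$ of genus at most $\ell^j$ with at least $(\ell-1)\ell^j$ rational points.
\item \textup{\cite{Ihara,TVZ}} For distinct primes $p$ and $w$, the modular curve $X_0(w)$ over $\mathbb F_{p^2}$ has genus at most $(w+1)/12$ and at least $(p-1)(w+1)/12$ rational points.
\end{enumerate}
\end{lemma}

\subsection{Multiquadratic fields}

In this subsection, $K=K_t$, and $d$ and $R$ are given by \eqref{eq:field}. The field $K$ is totally real of degree $d$. It lies in the cyclotomic field of conductor $R$, so the conductor--discriminant formula gives $|\Delta_K|\leq R^d$. Note also that $R\geq\max\{24,d\}$.

We embed $K$ in $\mathbb R^d$ through its real places and write $\|\cdot\|$ for the maximum norm. The word \emph{ideal} means a nonzero ideal of $\mathcal O_K$, and $\Nm$ denotes the absolute norm.

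\begin{lemma}\label{lem:blocks}
Let $w>p_t$ be a rational prime. Then $w\mathcal O_K$ is a product of $d/2$ pairwise coprime squarefree ideals, each of which has norm $w^2$ and at most two prime factors.
\end{lemma}

\begin{proof}
The prime $w$ is unramified. Its decomposition group is a cyclic subgroup of $(\mathbb Z/2\mathbb Z)^t$, and so has order one or two. If the order is two, take the $d/2$ primes above $w$. Otherwise, group the $d$ primes above $w$ into pairs.
\end{proof}

\begin{lemma}\label{lem:geometry}
Let $\fa$ and $\fd$ be ideals.
\begin{enumerate}
\item There is a nonzero $\alpha\in\fa$ with $\|\alpha\|\leq R^{1/2}(\Nm\fa)^{1/d}$. Consequently, $(\alpha)=\fa\fb$ for an ideal $\fb$ with $\Nm\fb\leq R^{d/2}$.
\item Every point of $\mathbb R^d$ is within distance $R^2(\Nm\fa)^{1/d}$ of an element of $\fa$.
\item For $B\geq1$ and $\varepsilon>0$, there are at most $B^{1+\varepsilon}(1+1/\varepsilon)^d$ ideals of norm at most $B$. In particular, at most $(2R)^d$ ideals have norm at most $R^{d/2}$.
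\item The elements $z\in K^\times$ such that $(z)=\fd\fm^2$ for some ideal $\fm$ lie in at most $(4R)^d$ classes modulo squares.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $\fa$ has covolume $|\Delta_K|^{1/2}\Nm\fa$. Minkowski's theorem, applied to a cube, gives (i).

For this $\alpha$, the $d$ elements $\alpha\prod_{i\in I}\sqrt{p_i}$, with $I\subseteq\{1,\ldots,t\}$, belong to $\fa$ and form a basis of $\mathbb R^d$. Each has maximum norm at most $R(\Nm\fa)^{1/d}$. Rounding the coordinates of a point in this basis moves it by at most $\frac d2R(\Nm\fa)^{1/d}$. Since $d\leq R$, we obtain (ii).

The number of ideals in (iii) is at most $B^{1+\varepsilon}\zeta_K(1+\varepsilon)$, and
\[
 \zeta_K(1+\varepsilon)\leq\zeta(1+\varepsilon)^d\leq(1+1/\varepsilon)^d.
\]
The last assertion of (iii) is the case $\varepsilon=1$.

By (i) and (iii), the class number of $K$ is at most $(2R)^d$. The quotient of two elements as in (iv) generates the square of a fractional ideal. Modulo squares, the elements with this property form an extension of the $2$-torsion of the class group by $\mathcal O_K^\times/(\mathcal O_K^\times)^2$. The latter group has order $2^d$, and (iv) follows.
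\end{proof}

\section{Collisions in ray class groups}\label{sec:collisions}

We prove Theorem~\ref{thm:curve} by counting one set of triples in two ways. Collisions in the groups $\Pic^0_M(Y)$ give the lower bound. For the upper bound, we sort the triples according to the zeros of $1-x$ that have not been prescribed.

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Put $N=kh$, and choose disjoint sets $P,Q\subseteq Y(\Fq)$ of size $N$. Let $\mathcal T$ be the set of triples $(A,B,M)$ such that $A$ and $B$ are distinct $h$-element subsets of $P$, the set $M$ is an $m$-element subset of $Q$, and $A-B$ is trivial in $\Pic^0_M(Y)$.

\paragraph{The number of collisions.}
Fix $M$, and write $H=|\Pic^0_M(Y)|$ and $W=\binom Nh$. By the hypothesis and Lemma~\ref{lem:divisors}(i),
\[
 W\geq k^h\geq q^{m+2g}\geq2H.
\]
Fix one $h$-element subset $A_0\subseteq P$, and assign to every $h$-element subset $A$ the class of $A-A_0$. By Cauchy--Schwarz, the number of ordered pairs of distinct subsets with the same class is at least
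\[
 \frac{W^2}{H}-W\geq\frac{W^2}{2H}\geq\frac{k^{2h}}{2q^{2g+m-1}}.
\]
There are $\binom Nm\geq k^m$ choices of $M$. Hence,
\begin{equation}\label{eq:triples-lower}
 |\mathcal T|\geq\frac{k^{2h+m}}{2q^{2g+m-1}}.
\end{equation}

\paragraph{The remaining zeros.}
For each $(A,B,M)\in\mathcal T$, there is a unique function $x$ with $\dv(x)=A-B$ that equals one on $M$. It is nonconstant because $A\ne B$. Its divisor of zeros is $A\setminus B$ and its divisor of poles is $B\setminus A$, so its zeros are simple.

The function $1-x$ has the same poles as $x$, and it vanishes on $M$. Its divisor of zeros is therefore $M+U$, where $U$ is effective and
\begin{equation}\label{eq:degree-U}
 \deg U=|A\setminus B|-m=h-m-|A\cap B|.
\end{equation}
For an effective divisor $U$, let $Z(U)$ be the number of distinct functions $x$ that arise from triples with this value of $U$. Put $Z=\max_UZ(U)$.

The pair $(x,U)$ determines $M$, $A\setminus B$ and $B\setminus A$. It remains to specify $A\cap B$. By \eqref{eq:degree-U}, there are at most $\binom N{h-m-\deg U}$ ways to do so. Lemma~\ref{lem:divisors}(ii) now gives
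\begin{equation}\label{eq:triples-upper}
\begin{aligned}
 |\mathcal T|
 &\leq Z\sum_{i=0}^{h-m}2q^{2g+i}\binom N{h-m-i}\\
 &\leq2Zq^{2g+h-m}\sum_{j\geq0}\frac{(N/q)^j}{j!}
 =2Zq^{2g+h-m}\,\mathrm e^{N/q}.
\end{aligned}
\end{equation}

\paragraph{The choice of $S$.}
Comparing \eqref{eq:triples-lower} and \eqref{eq:triples-upper}, and using $q\geq4$, we find
\[
 Z\geq\frac{k^{2h+m}}{4q^{h+4g-1}\,\mathrm e^{N/q}}
 \geq\frac{k^{2h+m}}{q^{h+4g}\,\mathrm e^{kh/q}}.
\]
Choose $U$ with $Z(U)=Z$, and let $S$ consist of $P$, $Q$ and the support of $U$. Then $|S|\leq2N+h=(2k+1)h$. For each of the $Z$ functions attached to $U$, all zeros and poles of $x$ and of $1-x$ lie in $S$.
\end{proof}

\section{Exponential growth in positive characteristic}\label{sec:positive}

We now apply Theorem~\ref{thm:curve} to the curves of Lemma~\ref{lem:towers}. The value $\kappa=5/12$ lies between $\sqrt2-1$ and $1/2$, and it gives the exponent $5/6$ in Theorem~\ref{thm:positive}.

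\subsection{The main estimate}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Let $\ell_0\geq12$ be a sufficiently large absolute constant. If $p\geq\ell_0$, put $\ell=p$. Otherwise, let $\ell$ be the least power of $p$ that is at least $\ell_0$, so that $\ell\leq\ell_0^2$. In both cases $\ell\asymp p$. Set
\[
 q=\ell^2,\qquad k=\lceil q^{5/12}\rceil\leq2\ell^{5/6}.
\]

There are curves $Y_1,Y_2,\ldots$ over $\Fq$ and real numbers $1\leq G_1<G_2<\cdots$, tending to infinity, such that
\begin{equation}\label{eq:sequence}
 g(Y_j)\leq G_j,\qquad |Y_j(\Fq)|\geq(\ell-1)G_j,\qquad
 G_1\ll1,\qquad G_{j+1}\ll G_j.
\end{equation}
If $p<\ell_0$, this follows from Lemma~\ref{lem:towers}(i), since $\ell$ is bounded. If $p\geq\ell_0$, apply Lemma~\ref{lem:towers}(ii) to the primes $w\geq11$ other than $p$. Bertrand's postulate then gives $G_{j+1}\leq4G_j$.

Fix $j$, write $g=g(Y_j)$, and put
\[
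 n=\lceil120G_j\rceil,\qquad h=12n,\qquad m=5n-2g.
\]
Since $g\leq n/120$, we have $1\leq m\leq h$. Moreover, $k^h\geq q^{5n}=q^{m+2g}$. For large $\ell_0$, we also have
\[
 2kh\leq48\cdot121\,\ell^{5/6}G_j\leq(\ell-1)G_j.
\]
Thus Theorem~\ref{thm:curve} applies to $Y_j$. It gives a set $S$ with
\begin{equation}\label{eq:S-size}
 |S|\leq36kn\leq4356\,kG_j,
\end{equation}
and a number $Z$ of solutions satisfying
\[
\begin{aligned}
 \frac{\log Z}{\log q}
 &\geq\frac5{12}(29n-2g)-12n-4g-\frac{12kn}{q\log q}\\
 &=\frac n{12}-\frac{29}6g-\frac{12kn}{q\log q}.
\end{aligned}
\]
The second term on the last line is at most $n/24$ in absolute value. The third is at most $n/48$ in absolute value if $\ell_0$ is large. Consequently,
\begin{equation}\label{eq:Z-size}
 \log Z\geq\frac n{48}\log q\gg G_j.
\end{equation}

If $s\geq Cp^{5/6}$ and $C$ is large enough, then $4356\,kG_1\leq s$. Choose the largest $j$ for which $4356\,kG_j\leq s$. By \eqref{eq:S-size}, we have $|S|\leq s$. By \eqref{eq:sequence}, we have $G_j\gg s/k\gg sp^{-5/6}$. The required bound now follows from \eqref{eq:Z-size}.
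\end{proof}

\subsection{The equation with coefficients}

The definition of $M_p(r)$ requires that no power of $(a,b)$ belong to the group. We meet this condition by selecting solutions with a common zero.

\begin{proof}[Proof of Corollary~\ref{cor:order}]
The upper bound is \eqref{eq:KP}. For the lower bound, apply Theorem~\ref{thm:positive} with $s=\lfloor r/2\rfloor$, and let $\Gamma$ be the group of $S$-units. Each of the resulting functions $x$ has a simple zero in $S$. Hence there is a place $v\in S$ such that $v(x)=1$ for at least $s^{-1}\exp(csp^{-5/6})$ of the solutions $(x,y)$.

Let $(a,b)$ be one of these solutions, and define
\[
 G=\{(u_1,u_2)\in\Gamma^2:v(u_1)=0\}.
\]
This group has rank at most $r$. Since $v(a^n)=n$, we have $(a,b)^n\notin G$ for every $n\geq1$. For each selected solution $(x,y)$, the pair $(x/a,y/b)$ lies in $G$ and solves \eqref{eq:general}. Thus $M_p(r)\geq s^{-1}\exp(csp^{-5/6})$, which is at least $\mathrm e^{c_pr}$ for a suitable $c_p>0$ and all large $r$.
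\end{proof}

\subsection{Elliptic curves}

The same solutions give many elliptic curves with prescribed bad reduction. These curves are neither twists nor Frobenius twists of one another.

\begin{corollary}\label{cor:elliptic}
Let $p\geq5$, and let $K$, $S$ and $s$ be as in Theorem~\ref{thm:positive}. There are at least $\frac16\exp(csp^{-5/6})$ elliptic curves over $K$ with good reduction outside $S$ whose $j$-invariants are distinct and are not $p$-th powers.
\end{corollary}

\begin{proof}
For a solution $(x,y)$, consider the Legendre curve $V^2=T(T-1)(T-x)$. Its coefficients are integral outside $S$, and its discriminant $16x^2y^2$ is an $S$-unit. Its $j$-invariant is
\[
 \frac{256(x^2-x+1)^3}{x^2(x-1)^2}.
\]
Each value of this expression comes from at most six values of $x$. At a simple zero of $x$ it has a pole of order two, so it is not a $p$-th power.
\end{proof}

\section{A quadratic extension with many solutions}\label{sec:quadratic}

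In this section we prove Theorem~\ref{thm:quadratic}. We construct a large family of solutions, each defined over some extension of $K_t$ of degree at most two. We then show that many of them share both the extension and the set $S$.

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Write $K=K_t$ and $\Lambda=\log R$. The definition of $m$ and the inequality $R\geq24$ give
\begin{equation}\label{eq:absorb}
 d\leq m,\qquad 24^d\leq R^d\leq\mathrm e^m.
\end{equation}
Apply Lemma~\ref{lem:blocks} to every rational prime in $(X/2,X]$, and call the resulting ideals \emph{blocks}. There are at least $5km$ blocks. They are pairwise coprime and coprime to $2$, and their norms lie between $(X/2)^2$ and $X^2$.

\paragraph{Elements composed of blocks.}
Put $N=2km$, and fix a set $\mathcal P$ of $N$ blocks. For a $2m$-element subset $A\subseteq\mathcal P$, let $\fa_A$ be the product of its members. Lemma~\ref{lem:geometry}(i) provides $\alpha_A\in\mathcal O_K$ such that
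\begin{equation}\label{eq:alpha}
 (\alpha_A)=\fa_A\fb_A,\qquad \Nm\fb_A\leq R^{d/2},\qquad
 \|\alpha_A\|\leq R^{1/2}X^{4m/d}.
\end{equation}
By Lemma~\ref{lem:geometry}(iii) and \eqref{eq:absorb}, there are at most $(2R)^d\leq\mathrm e^{2m}$ possibilities for $\fb_A$. Hence there are an ideal $\fb$ and a family $\mathcal A$ of such subsets with $\fb_A=\fb$ for all $A\in\mathcal A$ and
\[
 |\mathcal A|\geq\mathrm e^{-2m}\binom N{2m}\geq\mathrm e^{-2m}k^{2m}.
\]
The ideal $\fb$ has at most $\log_2R^{d/2}\leq m$ prime factors. Since $5km\geq2N+m$, we can choose a set $\mathcal Q$ of $N$ blocks that is disjoint from $\mathcal P$ and whose members are coprime to $\fb$.

\paragraph{Square roots modulo $\fm^2$.}
For an $m$-element subset $M\subseteq\mathcal Q$, let $\fm=\fm_M$ be the product of its members. This ideal has at most $2m$ prime factors, and it is coprime to $2\alpha_A$ for every $A\in\mathcal A$. The quadratic characters of $\alpha_A$ at these primes form one of at most $4^m$ patterns.

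Let $\mathcal T$ be the set of triples $(A,B,M)$ with $A,B\in\mathcal A$ for which $\alpha_A$ and $\alpha_B$ have the same pattern at the primes dividing $\fm_M$. We allow $A=B$. Cauchy--Schwarz gives
\begin{equation}\label{eq:number-triples}
 |\mathcal T|\geq\binom Nm\frac{|\mathcal A|^2}{4^m}
 \geq\frac{k^{5m}}{4^m\,\mathrm e^{4m}}.
\end{equation}

Fix a triple in $\mathcal T$, and put $F=\alpha_A\alpha_B$. This element is a nonzero square modulo every prime dividing $\fm$. By Hensel's lemma and the Chinese remainder theorem, it is a square modulo $\fm^2$. Set
\[
 \rho=R^2X^{4m/d}.
\]
Since $\Nm(\fm^2)\leq X^{4m}$, Lemma~\ref{lem:geometry}(ii) shows that every residue class modulo $\fm^2$ has a representative within distance $\rho$ of $(3\rho,\ldots,3\rho)$. We may therefore choose $a\in\mathcal O_K$ such that $a^2\equiv F\pmod{\fm^2}$ and all conjugates of $a$ lie in $[2\rho,4\rho]$.

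By \eqref{eq:alpha}, we have $\|F\|\leq\rho^2$. Thus all conjugates of
\[
 z=a^2-F
\]
lie in $[3\rho^2,17\rho^2]$. In particular, $z$ is totally positive. Write $(z)=\fd\fm^2$, where $\fd$ is an ideal. Using $\Nm\fm\geq(X/2)^{2m}$ and \eqref{eq:absorb}, we obtain
\begin{equation}\label{eq:cofactor}
 \Nm\fd\leq\frac{(17\rho^2)^d}{(X/2)^{4m}}
 =17^dR^{4d}\,16^mX^{4m}
 \leq\mathrm e^{8m}X^{4m}.
\end{equation}

\paragraph{Fixing the extension.}
Apply Lemma~\ref{lem:geometry}(iii) with $\varepsilon=1/\Lambda$. Since $\Lambda\geq1$ and $\log X\leq\Lambda$, we have
\[
 (\mathrm e^{8m}X^{4m})^{1/\Lambda}\leq\mathrm e^{12m},\qquad
 (1+\Lambda)^d\leq R^d\leq\mathrm e^m.
\]
Hence at most $\mathrm e^{21m}X^{4m}$ ideals satisfy \eqref{eq:cofactor}. For each of them, Lemma~\ref{lem:geometry}(iv) leaves at most $(4R)^d\leq\mathrm e^{2m}$ possibilities for the class of $z$ modulo squares.

By \eqref{eq:number-triples}, there is a subset $\mathcal T'\subseteq\mathcal T$ on which both $\fd$ and the square class of $z$ are constant, with
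\begin{equation}\label{eq:popular}
 |\mathcal T'|\geq\frac{k^{5m}}{4^m\,\mathrm e^{27m}X^{4m}}.
\end{equation}
The field $L=K(\sqrt z)$ is the same for all triples in $\mathcal T'$. It is totally real because $z$ is totally positive.

Let $S$ consist of the archimedean places of $L$ and the places that divide $2\fb\fd$ or a block in $\mathcal P\cup\mathcal Q$. By \eqref{eq:cofactor} and the lower bound for $k$, the number of prime factors of $\fd$ is at most $\log_2(\mathrm e^{8m}X^{4m})\leq km$. So the finite places in $S$ lie above at most
\[
 d+m+km+4N\leq2m+9km
\]
primes of $K$. It follows that $|S|\leq2d+2(2m+9km)\leq24km$.

\paragraph{The solutions.}
For each triple in $\mathcal T'$, choose a square root of $z$ in $L$ and define
\[
 x=\frac{a+\sqrt z}{a-\sqrt z},\qquad
 y=1-x=\frac{-2\sqrt z}{a-\sqrt z}.
\]
The elements $a\pm\sqrt z$ are algebraic integers, and their product $F$ is an $S$-unit. Hence each of them is an $S$-unit. The same holds for $2$ and for $\sqrt z$, since $(z)=\fd\fm^2$. Thus $(x,y)$ is a solution of \eqref{eq:unit} in $S$-units.

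It remains to bound the number of triples that give the same $x$. We have
\[
 \frac{(1-x)^2}{4x}=\frac zF,\qquad
 \left(\frac zF\right)=\fd\,\fb^{-2}\,\fm_M^2\,(\fa_A\fa_B)^{-1},
\]
where the second identity is an equality of fractional ideals of $K$. The ideals $\fd$ and $\fb$ are fixed, and the blocks in $\mathcal P$ are coprime to those in $\mathcal Q$. Therefore $x$ determines both $M$ and the product $\fa_A\fa_B$. This product consists of $4m$ blocks, counted with multiplicity, and so arises from at most $2^{4m}$ pairs $(A,B)$.

By \eqref{eq:popular} and the inequality $64<\mathrm e^5$, the number of distinct solutions is at least
\[
 \frac{|\mathcal T'|}{16^m}
 \geq\left(\frac{k^5}{\mathrm e^{32}X^4}\right)^m
 \geq\mathrm e^{3m},
\]
where the last step uses $k\geq\mathrm e^7X^{4/5}$.
\end{proof}

\section{The lower bound in characteristic zero}\label{sec:zero}

To finish, we choose $X$ just large enough to supply the blocks required by Theorem~\ref{thm:quadratic}.

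\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $t$ be large, and retain the notation $d=2^t$, $\Lambda=\log R$ and $m=\lceil d\Lambda\rceil$. The prime number theorem gives $\Lambda\asymp p_t\asymp t\log t$. Put
\[
 X=(720\,\mathrm e^7\Lambda\log\Lambda)^5,\qquad
 k=\lceil\mathrm e^7X^{4/5}\rceil.
\]
For all sufficiently large $t$, we have
\[
 2p_t\leq X\leq R,\qquad \log X\leq6\log\Lambda,\qquad
 \pi(X)-\pi(X/2)\geq\frac{X}{3\log X}.
\]
Since $k\leq2\mathrm e^7X^{4/5}$ and $m\leq2d\Lambda$, it follows that
\[
 \frac d2\bigl(\pi(X)-\pi(X/2)\bigr)
 \geq\frac{dX}{36\log\Lambda}
 =20\,\mathrm e^7d\Lambda X^{4/5}
 \geq5km.
\]
Theorem~\ref{thm:quadratic} therefore gives a totally real field and a set of at most
\[
 s_t=24km\asymp2^t\Lambda^5(\log\Lambda)^4
\]
places for which \eqref{eq:unit} has at least $\mathrm e^{3m}$ solutions.

The numbers $s_t$ tend to infinity and satisfy $s_{t+1}\ll s_t$. Given a sufficiently large $s$, choose the largest $t$ with $s_t\leq s$. Then $m\gg s/k$ and $t\leq\log_2s$. Finally,
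\[
 k\ll(\Lambda\log\Lambda)^4\ll t^4(\log t)^8\ll(\log s)^4(\log\log s)^8.
\]
Substituting this estimate into $m\gg s/k$ proves the theorem.
\end{proof}

\end{document}
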